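\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheoremstyle{plain2}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{.5em}
 {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{plain2}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\G{\mathcal{G}}
\def\la{\lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\sc Periodic solutions for wave equations with large forcing on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for almost every $\omega>0$, the equation
$$
u_{tt}-\Delta u+mu+u^p=f(\omega t,x)
$$
has infinitely many smooth solutions of period $2\pi/\omega$. Here $x$ lies in a flat torus of any dimension, $p\ge3$ is an odd integer, $m\in\R$, and $f$ is smooth, periodic and even in time. No smallness is required of $f$, and $p$ may be supercritical. The solutions are close to large oscillations which do not depend on $x$. As an application we treat the Neumann problem in a box.
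\end{abstract}

\section{Introduction}
This paper is concerned with the forced vibration problem
\begin{equation}\label{main}
\left\{\begin{array}{ll}
u_{tt}-\Delta u+mu+u^p=f(\omega t,x)\quad&\text{ in }\R\times\T,\\
u(t+2\pi/\omega,x)=u(t,x).
\end{array}\right.
\end{equation}
Here $\T=\R^n/\Gamma$ is a flat torus, $n\ge1$, $p\ge3$ is an odd integer, $m\in\R$, and the real function $f$ is $2\pi$--periodic in its first variable. For typical $\omega$ this is a small divisor problem, and the existing theory (see \cite{Bo,BB1,BM}) produces solutions in a perturbative regime. We ask whether \eqref{main} remains solvable when the force has arbitrary size.

To state the answer, set $\beta=2/(p-1)$ and let $U$ be the even solution of
\begin{equation}\label{ode}
U''+U^p=0
\end{equation}
with minimal period $2\pi$ and $U(0)>0$.

\begin{teo}\label{T1}
Let $f\in C^\infty(\R\times\T)$ be $2\pi$--periodic and even in the first variable. Then, for almost every $\omega>0$, there exists $k_0$ such that for every integer $k\ge k_0$ problem \eqref{main} has a smooth real solution $u_k$, even in $t$, and
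\begin{equation}\label{asym}
\sup_{t,x}\left|(k\omega)^{-\beta}u_k(t,x)-U(k\omega t)\right|\to0\quad\text{ as }k\to\infty.
\end{equation}
In particular \eqref{main} has infinitely many solutions.
\end{teo}

The construction respects reflections in space, and so it also applies to a membrane with free edges.

\begin{teo}\label{T2}
Let $\mathcal B=(0,a_1)\times\dots\times(0,a_n)$, and let $f$ be as in Theorem \ref{T1} on the torus with periods $2a_1,\dots,2a_n$, and even in each $x_j$. Then the same conclusion holds for the problem in $\R\times\mathcal B$ with homogeneous Neumann boundary conditions.
\end{teo}

A model case is the cubic equation driven by a single harmonic.

\begin{coro}
Let $g\in C^\infty(\T)$ be real. For almost every $\omega>0$ the equation $u_{tt}-\Delta u+u^3=g(x)\cos\omega t$ has infinitely many smooth solutions of period $2\pi/\omega$.
\end{coro}

Three limitations should be stated. The null set of excluded frequencies depends on $f$, and we obtain nothing for a prescribed $\omega$. The evenness of $f$ is used to fix the phase of the oscillation, and we do not know how to remove it. Finally, Dirichlet conditions are not covered.

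Let us describe the method. Problem \eqref{main} contains no small parameter, so we create one by looking near a large solution of the unforced equation which depends only on $t$ and oscillates $k$ times in a period. For the forced Duffing equation this idea goes back to Morris \cite{Mo}. Near such an oscillation the response to a smooth force has size $k^{-2}$. Moreover, long waves travel on this background with the speed $\sqrt{(p-1)/(p+3)}$ in the limit $k\to\infty$. Hence a single Diophantine condition controls all the spatial frequencies below a small power of $k$, and this suffices to solve the equation up to an error smaller than every power of $1/k$.

The linearized operator at this approximate solution has a potential of size $k^2$, so it is far from the free wave operator. However, every loss due to the potential is a fixed power of $k$, and the accuracy of the approximation pays for all of them. The same balance is used by Malchiodi and Montenegro \cite{MM} for elliptic boundary layers. We conclude with a Newton scheme of the type introduced by Craig and Wayne \cite{CW}. In it we use the separation of singular sites, due to Bourgain \cite{Bo}, together with the decay norms and the eigenvalue monotonicity argument of Berti and Bolle \cite{BB1,BB2}. Since the dependence on $k$ is essential, we prove all these steps in the form that we need.

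We now recall what was known. For a string whose period is a rational multiple of its length, the theory starts with the papers of Rabinowitz \cite{R1,R2}; see the survey \cite{Br}. In that setting Tanaka \cite{Ta} found infinitely many solutions for power nonlinearities and forces of any size. These variational arguments rely on the compactness of the inverse of the wave operator away from its kernel. They extend to some special geometries, such as spheres \cite{Z}, under growth restrictions. On tori the compactness fails for typical periods and, when $n\ge2$, even for the square torus and the period $2\pi$.

For typical periods, small solutions were constructed in \cite{CW} for $n=1$ and in \cite{Bo} in higher dimension. The result closest to ours is that of Berti and Bolle \cite{BB1}, who solve $u_{tt}-\Delta u+mu=\varepsilon F(\omega t,x,u)$ on the standard torus for a large set of $(\varepsilon,\omega)$ with $\varepsilon$ small. It was extended to compact Lie groups and homogeneous spaces in \cite{BP} and to arbitrary flat tori in \cite{BM}. These works allow more general nonlinearities than we do and need no parity, but for \eqref{main} they require a small force. To our knowledge, for $n\ge2$ not even one solution was known to exist for a general large force and typical $\omega$.

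Section \ref{s2} fixes the functional setting. The approximate solution is built in Section \ref{s3}, and the linearized operator is inverted in Section \ref{s4}. Section \ref{s5} contains the iteration and the measure estimate, from which the theorems are deduced in Section \ref{s6}. Two auxiliary facts, on equation \eqref{ode} and on singular sites, are proved in the Appendix.

\section{Functional setting and notations}\label{s2}
Put $\la=\omega^{-2}$ and $u(t,x)=\omega^\beta v(\omega t,x)$. Since $\beta p=\beta+2$, problem \eqref{main} becomes
\begin{equation}\label{F}
F(v):=v_{tt}-\la\Delta v+\la mv+v^p-f_\la=0,\qquad f_\la=\la^{1+\beta/2}f.
\end{equation}
Unless otherwise stated, functions of $t$ are complex valued, even and $2\pi$--periodic.

Let $\Gamma^*$ be the lattice of those $l\in\R^n$ for which $e^{il\cdot x}$ is defined on $\T$. For $v=\sum_{l\in\Gamma^*}v_l(t)e^{il\cdot x}$ with continuous coefficients, and for $s\ge0$, we set
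$$
|v|_s=\sum_l\jp{l}^s\|v_l\|_\infty,\qquad\jp{l}=1+|l|,
$$
and we call $X_s$ the corresponding Banach space. From $\jp{l_1+\dots+l_q}\le q\max_i\jp{l_i}$ we get
\begin{equation}\label{prod}
|w_1\cdots w_q|_0\le\prod_i|w_i|_0,\qquad
|w_1\cdots w_q|_s\le q^s\sum_i|w_i|_s\prod_{j\ne i}|w_j|_0.
\end{equation}
For $N\ge1$ the projection $P_N$ on the modes $|l|\le N$ satisfies
\begin{equation}\label{smooth}
|P_Nv|_s\le(2N)^s|v|_0,\qquad|(1-P_N)v|_0\le N^{-s}|v|_s.
\end{equation}

Next we select the admissible parameters. Fix a compact interval $I\subset(0,\infty)$ and set
$$
\kappa=\frac{p-1}{p+3},\qquad d=n+1,\qquad\varphi_\la\big((j,l),(j',l')\big)=\la\,l\cdot l'-jj'.
$$
For $\gamma\in(0,1)$, let $D_\gamma$ be the closed set of $\la\in I$ such that
\begin{equation}\label{D1}
\big|\kappa\la|l|^2-j^2\big|\ge\gamma\jp{l}^{-n}\quad\text{ for all }l\in\Gamma^*\setminus\{0\},\ j\in\Z,
\end{equation}
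and
\begin{equation}\label{D2}
\big|\det\big(\varphi_\la(e_i,e_h)\big)_{i,h}\big|\ge\gamma M^{-d^2-2}
\end{equation}
for every integer $M\ge1$ and all linearly independent $e_1,\dots,e_r\in\Z\times\Gamma^*$ of length at most $M$.

\begin{lemma}\label{Ldio}
We have $|I\setminus D_\gamma|\le C\gamma$, with $C$ independent of $\gamma$.
\end{lemma}
\begin{proof}
For a given $l$, condition \eqref{D1} can fail only for $|j|\le C\jp{l}$, each time on an interval of length at most $C\gamma\jp{l}^{-n-2}$. The total is at most $C\gamma\sum\jp{l}^{-n-1}$.

For \eqref{D2}, write $e_i=(j_i,l_i)$, $\Lambda=(l_i\cdot l_h)$ and $J=(j_i)$. The determinant equals $\la^{r-1}(c_1\la-c_2)$, where $c_1=\det\Lambda\ge0$ and $c_2=J^T{\rm adj}(\Lambda)J\ge0$. The sum
$$
c_1+c_2=\det(\Lambda+JJ^T)=|e_1\wedge\dots\wedge e_r|^2
$$
is bounded below by a positive constant, because $e_1\wedge\dots\wedge e_r$ is a nonzero element of a fixed lattice. Thus either $c_1$ is bounded below, or $|c_1\la-c_2|$ is bounded below on $I$. In both cases \eqref{D2} fails on a set of measure at most $C\gamma M^{-d^2-2}$. There are at most $CM^{d^2}$ families for each $M$, and we sum over $M$.
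\end{proof}

From now on $I$ and $\gamma$ are fixed. Positive constants $c,C$ may depend on $\Gamma,p,m,f,I,\gamma$, and $C_s$ also on $s$. They never depend on $k$, $\la$, $N$ or on the step of the iteration.

We will obtain Lipschitz bounds in $\la$ by letting $\la$ be complex. Suppose that a Banach space valued map $\Phi$ is holomorphic in the complex $\rho$--neighborhood of a set $\G\subset\R$. Then
\begin{equation}\label{schwarz}
\|\Phi(\la)-\Phi(\la_0)\|\le2\rho^{-1}\sup\|\Phi\|\;|\la-\la_0|
\end{equation}
for $\la_0\in\G$ and $\la$ in that neighborhood. This is the Schwarz lemma if $|\la-\la_0|<\rho$, and it is trivial otherwise.

\section{Existence of an approximate solution}\label{s3}
Let $U_\sigma$ and $q_\sigma=\sigma+pU_\sigma^{p-1}$ be as in Lemma \ref{A1}. For a large integer $k$ we define
$$
\sigma=\la mk^{-2},\qquad z(t)=k^\beta U_\sigma(kt),\qquad Q(t)=\la m+pz^{p-1}=k^2q_\sigma(kt).
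$$
Then $z''+\la mz+z^p=0$. For $\la,\la'$ in a fixed complex disc containing $I$ in its interior,
\begin{equation}\label{Q}
|z|_s\le Ck^\beta,\qquad|Q|_s\le Ck^2,\qquad|Q(\la)-Q(\la')|_0\le C_*|\la-\la'|,
\end{equation}
with $C_*$ independent of $k$. The linearization $L$ of $F$ at $z$ acts on the mode $l$ as
$$
L_l=\partial_t^2+\la|l|^2+Q.
$$
Set $R=k^{\beta/(n+4)}$ and $\rho_0=R^{-n-3}$, and let $\Omega_0$ be the complex $\rho_0$--neighborhood of $D_\gamma$.

\begin{lemma}\label{Llow}
For $k$ large, $\la\in\Omega_0$ and $|l|\le R$, the operator $L_l$ is invertible and
\begin{equation}\label{low}
\|L_l^{-1}g\|_\infty\le C\jp{l}^{n+2}\|g\|_\infty,\qquad
\|L_l^{-1}g\|_\infty\le Ck^{-2}\jp{l}^{n+4}\|g\|_{C^3}.
\end{equation}
\end{lemma}
\begin{proof}
In the variable $\theta=kt$ we have $L_l=k^2(\partial_\theta^2+q_\sigma+\nu)$ with $\nu=\la|l|^2k^{-2}$. Even periodic functions correspond to Neumann conditions on $[0,k\pi]$.

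Let $A$ and $\vartheta$ be given by Lemma \ref{A1}, put $\zeta=k\vartheta$, and pick $\la_0\in D_\gamma$ with $|\la-\la_0|<\rho_0$. Then
$$
\zeta^2=\kappa\la_0|l|^2+O(R^2\rho_0+R^4k^{-2})=\kappa\la_0|l|^2+o(R^{-n}).
$$
Hence $|\zeta|\le C\jp{l}$ and $|{\rm Im}\,\zeta|\le1$. If $l\ne0$, condition \eqref{D1} gives $|\zeta^2-j^2|\ge c\jp{l}^{-n}$ for all $j\in\Z$, so that
$$
|\sin\pi\zeta|\ge2\dist(\zeta,\Z)\ge c\jp{l}^{-n-1}.
$$
If $l=0$, then $\vartheta=0$. Let $S_j=\sin(j\pi\vartheta)/\sin(\pi\vartheta)$, with $S_j=j$ when $\vartheta=0$. For $j\le k$ the number $S_j$ is a sum of $j$ exponentials of modulus at most $e^\pi$. Since $|\sin\pi\vartheta|\le C\jp{l}/k$, we have in all cases
$$
|S_j|\le Ck\quad(0\le j\le k),\qquad|S_k|\ge ck\jp{l}^{-n-2}.
$$

Let $y$ solve $y''+(q_\sigma+\nu)y=0$ with $y(0)=1$, $y'(0)=0$. The Cayley--Hamilton theorem gives $A^j=S_jA-S_{j-1}{\rm Id}$. Therefore
$$
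|y|\le Ck\ \text{ on }[0,k\pi],\qquad|y'(k\pi)|=|S_kA_{21}|\ge ck\jp{l}^{-n-2}.
$$
As $q_\sigma$ is even and $\pi$--periodic, $y(k\pi-\theta)$ solves the same equation. The Neumann Green function is thus
$$
-\frac{y(\min\{\theta,\theta'\})\,y(k\pi-\max\{\theta,\theta'\})}{y'(k\pi)},
$$
and its modulus is at most $Ck\jp{l}^{n+2}$. Integrating over $[0,k\pi]$ and dividing by $k^2$ we obtain the first estimate.

For the second one, note that for $\nu=0$ the monodromy matrix $-A$ has only the eigenvalue $-1$. So there are unique $\pi$--periodic solutions of
$$
\chi_0''+q_\sigma\chi_0=1,\qquad\chi_1''+q_\sigma\chi_1=-2\chi_0'.
$$
They are bounded in $C^2$ uniformly in $\sigma$; moreover $\chi_0$ is even and $\chi_1$ is odd. The even function $w=k^{-2}g\chi_0(kt)+k^{-3}g'\chi_1(kt)$ satisfies
$$
L_lw-g=k^{-2}g''(\chi_0+2\chi_1')(kt)+k^{-3}g'''\chi_1(kt)+\la|l|^2w.
$$
The right hand side is bounded by $Ck^{-2}\jp{l}^2\|g\|_{C^3}$, and we apply the first estimate to it.
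\end{proof}

\begin{prop}\label{Papp}
For $k$ large there is a holomorphic map $w:\Omega_0\to P_RX_0$, real valued for real $\la$, with the following property. For every $s$, if $k$ is large enough depending on $s$, then $v_0=z+w$ satisfies
$$
|w|_s\le C_sk^{-2},\qquad|F(v_0)|_s\le C_s,\qquad|F(v_0)|_0\le C_sk^{-s}.
$$
\end{prop}
\begin{proof}
Let $\mathcal N(w)=(z+w)^p-z^p-pz^{p-1}w$, so that $F(z+w)=Lw+\mathcal N(w)-f_\la$. Since $\beta(p-2)=2-\beta$, on the unit ball of $X_s$ we have
$$
|\mathcal N(w)-\mathcal N(\tilde w)|_s\le C_sk^{2-\beta}\big(|w|_s+|\tilde w|_s\big)|w-\tilde w|_s.
$$
Consider the map $\Psi(w)=L^{-1}P_R(f_\la-\mathcal N(w))$. The second estimate in \eqref{low} and the smoothness of $f$ give $|\Psi(0)|_s\le C_s'k^{-2}$. By the first estimate, the Lipschitz constant of $\Psi$ on the ball $|w|_s\le2C_s'k^{-2}$ is at most
$$
C_sR^{n+2}k^{-\beta}=C_sR^{-2}.
$$
For $k$ large the iterates $\Psi^j(0)$ therefore converge in this ball, uniformly on $\Omega_0$, to a fixed point $w$. It does not depend on $s$, it is holomorphic in $\la$, and it is real for real $\la$.

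Finally $F(v_0)=(1-P_R)(\mathcal N(w)-f_\la)$ is bounded in $X_s$. The last estimate follows from \eqref{smooth}, used with $(n+4)s/\beta$ in place of $s$.
\end{proof}

\section{Inversion of the linearized operator}\label{s4}
Here we show that an $L^2$ bound on the inverse implies bounds in every $X_s$, even if the potential is as large as a small power of the cutoff. Let $\alpha\in(0,1)$ be the exponent of Lemma \ref{A2}, and set
$$
\tau=n+2,\qquad s_1=(\tau+n+2)/\alpha,\qquad a=2\tau+2n+3.
$$
Operator norms without a subscript refer to $L^2$ functions of $(t,x)$, even in $t$.

\begin{prop}\label{Pinv}
Let $N$ be large, $\la_0\in D_\gamma$, $|\la-\la_0|\le N^{-2}$ and $|V|_{s_1}\le N^\alpha/4$. Assume that $H=P_N(\partial_t^2-\la\Delta+V)P_N$ is invertible on $P_NL^2$, with $\|H^{-1}\|\le2N^\tau$. Then, for $g=P_Ng$ and every $s\ge0$,
$$
|H^{-1}g|_0\le N^a|g|_0,\qquad
|H^{-1}g|_s\le C_sN^a\Big(|g|_s+\big(N^{s/2}+|V|_s\big)|g|_0\Big).
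$$
The threshold for $N$ does not depend on $s$.
\end{prop}
\begin{proof}
We regard operators as matrices $Y=(Y_{ll'})$ whose entries act on $L^2$ functions of $t$, and we set
$$
[Y]_s=\sum_{r\in\Gamma^*}\jp{r}^s\sup_{l-l'=r}\|Y_{ll'}\|.
$$
These norms satisfy \eqref{prod}, and $\|Y\|\le[Y]_0$. In particular $[Y^q]_s\le q^{s+1}[Y]_s[Y]_0^{q-1}$, so the Neumann series gives
\begin{equation}\label{neu}
[Y]_0\le\tfrac12\quad\Longrightarrow\quad[(1+Y)^{-1}]_0\le2,\quad[(1+Y)^{-1}]_s\le C_s(1+[Y]_s).
\end{equation}
Put $\mu_s=N^{s/2}+|V|_s$, and write $H=\mathcal D+W$ with $\mathcal D=\partial_t^2-\la_0\Delta$. Then $[W]_s\le|V|_s+1$ and $[W]_0\le N^\alpha/2$. Let $\mathcal S$ be the set of the sites $|l|\le N$ which are singular for $\la_0$ in the sense of Lemma \ref{A2}, and let $\mathcal R$ be the set of the remaining ones.

We first eliminate $\mathcal R$. There $\mathcal D^{-1}$ is diagonal, with entries of norm at most $N^{-\alpha}$. By \eqref{neu} the block $H_{\mathcal{RR}}$ has an inverse $G$, which we extend by zero, and
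$$
[G]_0\le2N^{-\alpha},\qquad[G]_s\le C_sN^{-\alpha}\big(1+N^{-\alpha}[W]_s\big).
$$
Consequently $GW$ and $WG$ have norm at most $1$ in $[\,\cdot\,]_0$ and at most $C_s\mu_s$ in $[\,\cdot\,]_s$. The Schur complement on $\mathcal S$ is $T=\mathcal D+Z$, where $Z=(W-WGW)_{\mathcal{SS}}$ satisfies
$$
[Z]_s\le C_s(N+|V|_s).
$$
Its inverse is a block of $H^{-1}$, so $\|T^{-1}\|\le2N^\tau$. Extending $T^{-1}$ by zero, we have
\begin{equation}\label{schur}
H^{-1}=G+(1-GW)\,T^{-1}(1-WG).
\end{equation}

We now divide $\mathcal S$ into clusters, two sites being in the same cluster if they are joined by a chain in $\mathcal S$ with steps at most $N^\alpha$. By Lemma \ref{A2} each cluster has diameter at most $N^{1/2}$. Let $Z_1$ consist of the entries of $Z$ which connect different clusters, and let $T_0=T-Z_1$. These entries have $|l-l'|>N^\alpha$, hence
$$
[Z_1]_0\le N^{-\alpha s_1}[Z]_{s_1}\le CN^{-\tau-n-1}.
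$$
It follows that $\|T_0^{-1}\|\le4N^\tau$. Since $T_0^{-1}$ does not connect different clusters,
$$
[T_0^{-1}]_0\le N^{\tau+n},\qquad[T_0^{-1}]_s\le C_sN^{\tau+n+s/2}.
$$
Thus $[T_0^{-1}Z_1]_0\le1/2$ and $[T_0^{-1}Z_1]_s\le C_sN^{\tau+n+1}\mu_s$. We apply \eqref{neu} to $T^{-1}=(1+T_0^{-1}Z_1)^{-1}T_0^{-1}$ and insert the result in \eqref{schur}. This yields
$$
[H^{-1}]_0\le CN^{\tau+n},\qquad[H^{-1}]_s\le C_sN^{2\tau+2n+1}\mu_s.
$$

It remains to pass from $L^2$ to $L^\infty$ in time. Let $h=H^{-1}g$ and $\|h\|_s=\sum\jp{l}^s\|h_l\|_{L^2}$. We have shown that
$$
\|h\|_0\le CN^{\tau+n}|g|_0,\qquad\|h\|_s\le C_sN^{2\tau+2n+1}\big(|g|_s+\mu_s|g|_0\big).
$$
From $h_{tt}=g+\la\Delta h-P_N(Vh)$ and the Sobolev inequality in $t$ we deduce
$$
|h|_s\le C\big(\|h\|_s+\|h_{tt}\|_s\big)\le C_s\big(|g|_s+N^2\|h\|_s+|V|_s\|h\|_0\big),
$$
and both estimates follow.
\end{proof}

\section{The iteration and the set of good parameters}\label{s5}
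We choose
$$
b=4a+s_1+4,\quad s_2=3b+2a+4,\quad N_0=k^{3/\alpha},\quad N_{i+1}=N_i^{3/2},\quad\rho_{i+1}=N_i^{-\tau-3}.
$$
Starting from $v_0$ and $\G_0=D_\gamma$, we define
$$
r_i=F(v_i),\qquad V_i=\la m+pv_i^{p-1},\qquad H_i=P_{N_i}(\partial_t^2-\la\Delta+V_i)P_{N_i},
$$
$$
\G_{i+1}=\big\{\la\in\G_i:\ H_i(\la)\text{ is invertible and }\|H_i(\la)^{-1}\|\le N_i^\tau\big\}.
$$
On the complex $\rho_{i+1}$--neighborhood $\Omega_{i+1}\subset\Omega_i$ of $\G_{i+1}$ we then set
$$
h_i=-H_i^{-1}P_{N_i}r_i,\qquad v_{i+1}=v_i+h_i.
$$
We also write $B_i(s)=1+|v_i|_s+|r_i|_s$.

\begin{prop}\label{Pit}
For $k$ large all the $v_i$ are well defined and holomorphic on $\Omega_i$, and real valued for real $\la$. Moreover
\begin{equation}\label{ind}
|r_i|_0\le N_i^{-b},\quad B_i(s_2)\le N_i^{s_2/2}\ \text{ on }\Omega_i,\qquad|h_i|_{s_1}\le N_i^{-\tau-5}\ \text{ on }\Omega_{i+1}.
\end{equation}
There is $\varepsilon_k\to0$, independent of $i$, such that for $\la\in\Omega_i$ and $\la_0\in\G_i$
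\begin{equation}\label{lip}
|(V_i-Q)(\la)|_0\le\varepsilon_k,\qquad|(V_i-Q)(\la)-(V_i-Q)(\la_0)|_0\le\varepsilon_k|\la-\la_0|.
\end{equation}
\end{prop}
\begin{proof}
The first two bounds in \eqref{ind} hold for $i=0$ by Proposition \ref{Papp}. Suppose that they hold for some $i$, and that the third one holds for all $j<i$. Then $|v_i|_{s_1}\le Ck^\beta$, so that
$$
|V_i|_{s_1}\le Ck^2\le k^3/4\le N_i^\alpha/4.
$$
In addition
$$
|V_0-Q|_0\le Ck^{-\beta}=C\rho_0/R\ \text{ on }\Omega_0,\qquad
|V_{j+1}-V_j|_0\le Ck^2|h_j|_0\le\rho_{j+1}/N_j\ \text{ on }\Omega_{j+1}.
$$
Applying \eqref{schwarz} to each of these differences, we obtain \eqref{lip} with $\varepsilon_k=C/R+2\sum_{j\ge0}N_j^{-1}$.

Let $\la\in\Omega_{i+1}$, and take $\la_0\in\G_{i+1}$ with $|\la-\la_0|<\rho_{i+1}$. By \eqref{Q} and \eqref{lip},
$$
\|H_i(\la)-H_i(\la_0)\|\le(N_i^2+C_*+1)\rho_{i+1}\le\tfrac12N_i^{-\tau}.
$$
Hence $\|H_i(\la)^{-1}\|\le2N_i^\tau$. So $h_i$ is well defined, holomorphic, and real for real $\la$. Since $|V_i|_s\le C_sk^2B_i(s)$ and $|r_i|_0\le k^{-2}$, Proposition \ref{Pinv} gives, for every $s$,
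\begin{equation}\label{h}
|h_i|_0\le N_i^a|r_i|_0,\qquad|h_i|_s\le C_sN_i^a\big(B_i(s)+N_i^{s/2}\big).
\end{equation}
In particular $|h_i|_{s_1}\le(2N_i)^{s_1}N_i^{a-b}\le N_i^{-\tau-5}$.

As $v_{i+1}=P_{N_i}v_{i+1}$, the new error is
$$
r_{i+1}=P_{N_i}\big(v_{i+1}^p-v_i^p-pv_i^{p-1}h_i\big)+(1-P_{N_i})\big(v_{i+1}^p-f_\la\big).
$$
We use \eqref{prod}, \eqref{smooth}, \eqref{h} and the bound $(|v_i|_0+1)^{p-1}\le Ck^2=o(N_i)$. They give, for every $s$,
\begin{align}
B_{i+1}(s)&\le C_sN_i^{a+1}\big(B_i(s)+N_i^{s/2}\big),\label{rec1}\\
|r_{i+1}|_0&\le N_i^{2a+1}|r_i|_0^2+C_sN_i^{a+1-s}\big(B_i(s)+N_i^{s/2}\big).\label{rec2}
\end{align}
Take $s=s_2$. Since $s_2/4\ge a+2$, the first inequality yields $B_{i+1}(s_2)\le N_i^{3s_2/4}=N_{i+1}^{s_2/2}$. By the choice of $b$ and $s_2$, the second one yields $|r_{i+1}|_0\le CN_i^{-3b/2-1}\le N_{i+1}^{-b}$. All the conditions imposed on $k$ are independent of $i$, so the induction is complete.
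\end{proof}

For real $\la$ the operator $H_i(\la)$ is self-adjoint, and the distance of its spectrum from $0$ is continuous in $\la$. Therefore the sets $\G_i$ are closed. We now show that few parameters are lost. The point is that, by \eqref{Q} and \eqref{lip}, the potential has a bounded Lipschitz constant in $\la$, although its size is $k^2$.

\begin{lemma}\label{Lmeas}
For $k$ large, $|\G_i\setminus\G_{i+1}|\le C/N_i$ for every $i\ge0$.
\end{lemma}
\begin{proof}
Fix $K\ge1$ with $K^2\ge C_*+2$, and let $k$ be so large that $K\le R$. For $\la\in\G_i$ we split the modes into $|l|\le K$ and $K<|l|\le N_i$, and write accordingly
$$
H_i=\begin{pmatrix}H'&E^*\\E&H''\end{pmatrix}.
$$
The eigenfunctions of the self-adjoint operator $L_l$ are continuous. By \eqref{low} its eigenvalues therefore have modulus at least $c\jp{l}^{-n-2}$. Together with \eqref{lip}, this shows that $\|(H')^{-1}\|\le C$. Since $H'$ is Lipschitz on $\G_i$ with constant $K^2+C_*+1$, its inverse is Lipschitz with constant $C$.

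As $Q$ does not depend on $x$, the block $E$ involves only $V_i-Q$. So its norm and its Lipschitz constant are at most $\varepsilon_k$. Hence the self-adjoint operator $T=H''-E(H')^{-1}E^*$ satisfies, for $\la>\la'$ in $\G_i$,
\begin{equation}\label{mono}
T(\la)-T(\la')\ge(K^2-C_*-C\varepsilon_k)(\la-\la')\ge\la-\la'.
\end{equation}

The operator $T$ has compact resolvent, and $T\le\partial_t^2+CN_i^2$. Let $\eta_1(\la)\ge\eta_2(\la)\ge\dots$ be its eigenvalues. By the min--max principle, $\eta_j<-1$ on $\G_i$ whenever $j>CN_i^{n+1}$. By the same principle and \eqref{mono}, we have $\eta_j(\la)-\eta_j(\la')\ge\la-\la'$.

If $T$ is invertible, then so is $H_i$, and $\|H_i^{-1}\|\le C(1+\|T^{-1}\|)$. Thus for $\la\in\G_i\setminus\G_{i+1}$ there is $j\le CN_i^{n+1}$ with $|\eta_j(\la)|\le CN_i^{-\tau}$. For each $j$ these $\la$ lie in an interval of length $CN_i^{-\tau}$. The total measure is at most $CN_i^{n+1-\tau}=C/N_i$.
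\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{s6}
\begin{proof}[Proof of Theorem \ref{T1}]
For $k$ large let $\G^{(k)}=\bigcap_i\G_i$. Lemma \ref{Lmeas} gives
\begin{equation}\label{meas}
|D_\gamma\setminus\G^{(k)}|\le C\sum_iN_i^{-1}\le Ck^{-3}.
\end{equation}

Fix $k$ and $\la\in\G^{(k)}$, and let us prove that the iterates converge to a smooth solution. Let $s\ge4a+8$. All the numbers $B_i(s)$ are finite. When $i$ is large, \eqref{rec1} shows that a bound $B_i(s)\le MN_i^{s/2}$, with $M\ge1$, passes from $i$ to $i+1$. So $B_i(s)=O(N_i^{s/2})$ as $i\to\infty$, and \eqref{rec2} becomes
$$
|r_{i+1}|_0\le N_i^{2a+1}|r_i|_0^2+O\big(N_i^{a+1-s/2}\big).
$$
Here $s$ is as large as we wish. Hence, if $|r_i|_0=O(N_i^{-q})$ for some $q\ge b$, the same holds with the exponent $(4q-4a-2)/3\ge q+2/3$. Starting from \eqref{ind}, we find that $|r_i|_0=O(N_i^{-q})$ for every $q$.

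By \eqref{smooth} and \eqref{h}, the series $\sum|h_i|_s$ converges for every $s$. So $v_i$ converges in every $X_s$ to a real function $v$. Passing to the limit in
$$
\partial_t^2v_i=r_i+\la\Delta v_i-\la mv_i-v_i^p+f_\la,
$$
we obtain $F(v)=0$. All the spatial derivatives of $v$ are continuous, and repeated use of the equation shows that $v\in C^\infty$. Moreover
$$
|v-z|_0\le|w|_0+\sum_i|h_i|_0\le Ck^{-2}.
$$
Since $U_\sigma\to U$ as $k\to\infty$, the functions $u_k(t,x)=\omega^\beta v(\omega t,x)$ solve \eqref{main} and satisfy \eqref{asym}.

By \eqref{meas} and the Borel--Cantelli lemma, almost every $\la\in D_\gamma$ belongs to $\G^{(k)}$ for all large $k$. We now let $\gamma\to0$ along a sequence, use Lemma \ref{Ldio}, and exhaust $(0,\infty)$ by countably many intervals $I$. The map $\la\mapsto\la^{-1/2}$ preserves null sets, so the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
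The reflections $x_j\mapsto-x_j$ commute with $\Delta$ and with the projections $P_N$, and they leave $f$ and $z$ invariant. Hence they leave $w$ invariant. By induction they commute with every $H_i$ and leave every $v_i$ invariant. The solutions $u_k$ are thus even and $2a_j$--periodic in $x_j$, and so $\partial_{x_j}u_k=0$ for $x_j=0$ and for $x_j=a_j$.
\end{proof}

\section{Appendix}
We begin with the oscillator and its linearization.

\begin{lemma}\label{A1}
For small complex $\sigma$ there is a holomorphic family $U_\sigma$ of even solutions to $U_\sigma''+\sigma U_\sigma+U_\sigma^p=0$, real for real $\sigma$, with $U_0=U$ and $U_\sigma(\theta+\pi)=-U_\sigma(\theta)$. Set $q_\sigma=\sigma+pU_\sigma^{p-1}$, and let $-A$ be the matrix which maps $(y(0),y'(0))$ to $(y(\pi),y'(\pi))$ for the equation
$$
y''+(q_\sigma+\nu)y=0.
$$
Then, for $\sigma$ and $\nu$ small, $\det A=1$, $|A_{21}|\ge c$ and
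$$
\tr A=2\cos\pi\vartheta,\quad\text{ where }\quad\vartheta^2=\kappa\nu\big(1+O(|\sigma|+|\nu|)\big).
$$
\end{lemma}
\begin{proof}
Equation \eqref{ode} is invariant under translations and under the scaling $U\mapsto s^\beta U(s\theta)$. So for $\sigma=\nu=0$ the normalized fundamental solutions are
$$
y_1=\frac{\beta U+\theta U'}{\beta U(0)},\qquad y_2=-\frac{U'}{U(0)^p}.
$$
Using $U(\theta+\pi)=-U(\theta)$ we find, for $\sigma=\nu=0$,
$$
A=\begin{pmatrix}1&0\\-\pi U(0)^{p-1}/\beta&1\end{pmatrix}.
$$
The even solutions of the linearized equation are the multiples of $y_1$, which is unbounded. Hence the implicit function theorem applies in the space of even $\pi$--antiperiodic functions, and it provides $U_\sigma$. The bound on $A_{21}$ follows by continuity, and $\det A=1$ because the Wronskian is constant. Since $U_\sigma'$ is an antiperiodic solution for $\nu=0$, we have $\tr A=2$ whenever $\nu=0$.

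At $\sigma=\nu=0$, variation of constants gives
$$
\partial_\nu A=A\int_0^\pi\begin{pmatrix}y_1y_2&y_2^2\\-y_1^2&-y_1y_2\end{pmatrix}d\theta,\qquad\text{ so }\quad\partial_\nu\tr A=A_{21}\int_0^\pi y_2^2.
$$
The identities $\int_0^\pi(U')^2=\int_0^\pi U^{p+1}$ and $\frac{p+1}2(U')^2+U^{p+1}=U(0)^{p+1}$ imply
$$
\int_0^\pi(U')^2=\frac{2\pi}{p+3}\,U(0)^{p+1}.
$$
Therefore $\partial_\nu\tr A=-2\pi^2/(\beta(p+3))=-\pi^2\kappa$, and
$$
2-\tr A=\pi^2\kappa\nu\big(1+O(|\sigma|+|\nu|)\big).
$$
To conclude, note that $2-2\cos\pi\vartheta=\pi^2\vartheta^2+O(\vartheta^4)$ is a locally invertible holomorphic function of $\vartheta^2$.
\end{proof}

The second fact is a version of Bourgain's separation lemma; compare \cite{Bo,BB1,BM}.

\begin{lemma}\label{A2}
There is $\alpha=\alpha(n)\in(0,1)$ such that the following holds for $N$ large and $\la\in D_\gamma$. Call $l\in\Gamma^*$ singular if $|\la|l|^2-j^2|\le N^\alpha$ for some $j\in\Z$. If two singular sites are joined by a chain of singular sites with steps at most $N^\alpha$, then their distance is at most $N^{1/2}$.
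\end{lemma}
\begin{proof}
Put $B=N^\alpha$. It is enough to consider chains of distinct sites $l_i$. Choose integers $j_i\ge0$ such that $\xi_i=(j_i,l_i)$ satisfies $|\varphi_\la(\xi_i,\xi_i)|\le B$. Then $|j_i-\sqrt\la\,|l_i||\le\sqrt B$, and so $|\xi_{i+1}-\xi_i|\le CB$.

Let $\ell_r$ be the supremum of the number of points in such a chain when the differences $\xi_h-\xi_i$ span a space of dimension at most $r$. Clearly $\ell_0=1$. Assume that $\ell_{r-1}$ is finite, and take a chain with more than $\ell_{r-1}$ points whose differences span a space $E$ of dimension $r$.

Each index $i$ belongs to a block of $\ell_{r-1}+1$ consecutive indices, and the differences within this block must span $E$. Hence $E$ has a basis $e_1,\dots,e_r$, made of vectors of the form $\xi_h-\xi_i$, with lengths at most $M=\lceil CB\ell_{r-1}\rceil$. For each such vector $e=\xi_h-\xi_i$,
$$
2|\varphi_\la(\xi_i,e)|=\big|\varphi_\la(\xi_h,\xi_h)-\varphi_\la(\xi_i,\xi_i)-\varphi_\la(e,e)\big|\le CM^2.
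$$
By \eqref{D2} the form $\varphi_\la$ is nondegenerate on $E$. Let $\Pi$ be the $\varphi_\la$--orthogonal projection on $E$, which does not depend on $i$. Cramer's rule and \eqref{D2} give
$$
|\Pi\xi_i|\le CM^{d^2+2d+3}\quad\text{ for every }i.
$$
Since $\xi_h-\xi_i=\Pi\xi_h-\Pi\xi_i$, the chain consists of distinct lattice points in a ball of radius $CM^{d^2+2d+3}$. Consequently
$$
\ell_r\le C(B\ell_{r-1})^{d(d^2+2d+3)}.
$$
By induction $\ell_d\le CB^{c_0}$, where $c_0$ depends only on $n$. The endpoints of any chain are thus at distance at most $B\ell_d\le B^{c_0+2}$ for $B$ large. We take $\alpha=1/(2c_0+4)$.
\end{proof}

\end{document}
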